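\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,framed,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{open}{Open Problem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{observation}[lemma]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\RP}{\textnormal{\textsc{RegionPeel}}}
\newcommand{\Price}{\textnormal{\textsc{Price}}}
\newcommand{\Peel}{\textnormal{\textsc{Peel}}}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\gain}{gain}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\lp}{lp}

\title{Dynamic Correlation Clustering Without Randomness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
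\maketitle

\begin{abstract}
In correlation clustering, every pair among $n$ objects is marked similar or
dissimilar, and one seeks a partition that contradicts as few labels as
possible. We consider the fully dynamic problem, where labels are flipped one
at a time.

Behnezhad, Charikar, Cohen-Addad, Ghafari and Ma maintain an expected
$2.997$-approximation in polylogarithmic update time. Cao et al.\ later reached
$1.485$, with failure probability $\delta$ at a given step and update time
$O(\log 1/\delta)$. Both algorithms are randomized. No deterministic
near-linear time constant approximation was known, even for static inputs.

We give a \emph{deterministic} algorithm that maintains a
$(1.3865+\eps)$-approximation in \emph{constant worst-case} update time. This
is the best ratio known in polynomial time, due to Garc\'ia-Soriano and Schohn.
Our main tool is a deterministic linear-time procedure that locates the dense
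parts of a sparse graph.
\end{abstract}

\section{Introduction}

An instance of correlation clustering is a graph $G=(V,E)$ with $n$ vertices
and $m$ edges. Edges are the similar pairs and non-edges the dissimilar ones.
A \emph{mistake} of a partition of $V$ is an edge between two clusters or a
non-edge inside a cluster. The cost of the partition is its number of mistakes,
and $\opt(G)$ is the minimum cost. In the fully dynamic problem each update
flips the label of one pair, and a clustering of low cost must be available
after every update.

\subsection*{Background on Correlation Clustering}

The problem goes back to Bansal, Blum and Chawla~\cite{BBC} and is
APX-hard~\cite{CGW}. The randomized \textsc{Pivot} algorithm~\cite{ACN} gives a
$3$-approximation in linear time. The best ratios come from the cluster LP of
Cao et al.~\cite{Cao24}, who obtained $1.485+\eps$. With randomization, this
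ratio is attainable in sublinear time~\cite{Cao25}. Garc\'ia-Soriano and
Schohn~\cite{GS} recently found a better rounding of the same LP, which gives
$1.3865+\eps$ in deterministic polynomial time or randomized sublinear time.

\subsection*{Dynamic Correlation Clustering and the Role of Randomness}

Against an oblivious adversary, the output of \textsc{Pivot} can be maintained
in polylogarithmic time~\cite{BDHSS}, and a $(3+\eps)$-approximation in constant
time~\cite{DMM}. Behnezhad, Charikar, Cohen-Addad, Ghafari and Ma~\cite{BCCGM}
were the first to get below $3$. Braverman et al.~\cite{BDPSW} handled an
adaptive adversary, with a large constant ratio. The strongest previous result
is that of Cao et al.~\cite{Cao26}, shown in the table below.

All of these algorithms are randomized. Cao et al.\ show that a deterministic
dynamic algorithm would follow from a deterministic static one whose running
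time is linear in the cost of a given starting clustering. But the fastest
deterministic constant approximation they record takes $O(nm)$
time~\cite{CLMNPT}, and ratio $3+\eps$ takes $\widetilde O(n^3)$
time~\cite{FKKT}. This leaves the following question.

\begin{open}\label{open}
Can a deterministic algorithm maintain any constant approximation of
correlation clustering in polylogarithmic update time?
\end{open}

\subsection*{Our Contribution}

We answer Open Problem~\ref{open} with constant update time, and with a smaller
ratio than those of the randomized dynamic algorithms. Throughout,
$\rho=1.3865$, and hidden constants may depend on the fixed accuracy
parameters.

\begin{framed}
\begin{theorem}[Fully Dynamic]\label{thm:dynamic}
For every fixed $\eps>0$, a deterministic algorithm maintains a
$(1.3865+\eps)$-approximate correlation clustering in $O(1)$ worst-case time
per label update, after $O(n+m)$ preprocessing. The ratio holds after every
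update, and the cluster of a vertex can be read in $O(1)$ time.
\end{theorem}
\end{framed}

\begin{center}\small
\begin{tabular}{llll}
\hline
 & Ratio & Update time & Guarantee\\
\hline
\cite{BCCGM} & $2.997$ & $\mathrm{polylog}\,n$, expected
 & in expectation, oblivious adversary\\
\cite{Cao26} & $1.485$ & $O(\log 1/\delta)$, worst case
 & probability $1-\delta$ per step, adaptive adversary\\
Theorem~\ref{thm:dynamic} & $1.3865+\eps$ & $O(1)$, worst case & deterministic\\
\hline
\end{tabular}
\end{center}

Theorem~\ref{thm:dynamic} rests on a new static result.

\begin{theorem}[Static]\label{thm:static}
For every fixed $\eps>0$, a $(1.3865+\eps)$-approximate clustering can be
computed deterministically in $O(n+m)$ time. Given a stored clustering and the
list $D$ of its mistakes, $O(|D|+1)$ time suffices to turn it into a
$(1.3865+\eps)$-approximate one and list the new mistakes.
\end{theorem}

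We do not improve the polynomial-time ratio. The constant $1.3865$ comes from
the rounding inequality of~\cite{GS}, which we use as a black box
(Lemma~\ref{lem:GS}). Without that inequality our proofs give both theorems
with ratio $2+\eps$ (Remark~\ref{rem:two}). The step from
Theorem~\ref{thm:static} to Theorem~\ref{thm:dynamic} is the rebuilding scheme
of~\cite{Cao26}.

\section{Our Techniques}

The central task is to reach cost $\rho\cdot\opt+\eps m$ in linear time. On a
dense graph, weak regularity~\cite{FK,FLZ} optimizes quadratic functions to
this accuracy, deterministically and in linear time. Garc\'ia-Soriano and
Schohn~\cite{GS} apply it to sparse graphs by first confining the unknown
cluster to a small vertex set. They try such a set for every starting vertex
and every size, which takes polynomial time. We need a single family of sets,
called \emph{regions}, whose squared sizes sum to $O(m)$. Each region may then
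be examined only $O(1)$ times.

\paragraph{Problem 1: Dense Parts Are Hidden.}
Suppose all degrees are about $d$, and a small fraction of the vertices lie in
near-cliques of size $d/2$. Exploring two steps from a vertex reveals its
near-clique, if it has one, in $O(d^2)$ time. We can afford $O(n/d)$
explorations. Random starting points would do, but a fixed choice can miss
every near-clique.

\paragraph{Fixing Problem 1: Estimating Four-Cycles.}
We explore only from vertices that lie on many four-cycles. Such an exploration
finds $\Omega(d^2)$ edges on $O(d)$ vertices, and these edges pay for it. To
recognize these vertices, we color the graph with $O(d)$ colors so that few
colors repeat within a neighborhood. We then look only at pairs of neighbors
whose colors are adjacent in an expander. Expanders were used to test
regularity of dense graphs in~\cite{KRT,FLZ}; our coloring lets all
neighborhoods of a sparse graph share one expander. The subgraphs we extract
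resemble the dense spots of~\cite{HKPSSS}.

Finding the coloring costs a logarithmic factor. We remove it by first solving
the problem on short chunks of the adjacency lists, where a set of colors fits
in $O(1)$ words. The result compresses the graph by a logarithmic factor.

\paragraph{Problem 2: One Cluster Disturbs Many Regions.}
Take the cells of a $d\times d$ board, adjacent when they share a row or a
column. The natural regions are the rows and columns. Removing one row changes
every column, and we cannot afford to examine them all again.

\paragraph{Fixing Problem 2: Rounding Lazily.}
As observed in~\cite{GS}, one can round the cluster LP by repeatedly removing
any set whose mistakes are paid for by certain budgets. We give each vertex a
small extra allowance. Then either a trivial set can be removed, or some region
$R$ contains a set with $\Omega(|R|^2)$ to spare. So a region without a good set
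can be ignored until it has changed by $\Omega(|R|^2)$, which happens $O(1)$
times.

\paragraph{From Edges to Mistakes.}
The dynamic algorithm must rebuild in time proportional to the current cost,
which can be far below $m$. It cannot read large clusters that have few
mistakes. We show that an optimal solution keeps the cores of such clusters
intact. Each other vertex then only needs to know its best reward for joining a
core, which we call its \emph{prize}.

\section{The \RP{} Algorithm}\label{sec:alg}

We use a word RAM with $\Theta(\log n)$-bit words. A one-time $O(n)$
initialization provides a table for locating a set bit, and scratch arrays
indexed by vertices, which are cleaned after each use. A stored clustering
consists of a label for each vertex, a doubly linked list and a size for each
cluster, and a stack of unused labels.

Let $e(A,B)$ count the edges between disjoint sets $A$ and $B$. Let $\gain(S)$
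be the number of edges inside $S$ minus the number of non-edges inside $S$. The
cost of a clustering is $|E|$ minus the total gain of its clusters.

\paragraph{Prizes.}
The input of \RP{} is a graph $H$ on at most $n$ vertices, with a prize
$p(v)\in\{0\}\cup\{2,\dots,n\}$ at each vertex. It represents the graph $H^p$,
obtained by adding for each $v$ a clique $Q_v$ of $p(v)$ new vertices, all
adjacent to $v$. We never build $H^p$, and we ignore empty sets $Q_v$.

A set is \emph{normal} if it is a subset of $V(H)$, a set $Q_v$, or a set
$Q_v+v$. Its \emph{value} is respectively its gain, $0$, or $p(v)$. A
clustering $\mathcal P$ of $H^p$ into normal sets, of total value
$\val(\mathcal P)$, satisfies
\begin{equation}\label{eq:val}
\cost(\mathcal P)=|E(H)|+p(V(H))-\val(\mathcal P).
\end{equation}
Let $\opt(H,p)$ be the least cost of such a \emph{normal clustering}.

The \emph{weight} $w(v)$ is the least power of two exceeding $\deg_H(v)+p(v)$.
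Put $w(S)=\sum_{v\in S\cap V(H)}w(v)$ and $W=w(V(H))$. Both $\opt(H,p)$ and the
value of any normal clustering are at most $W$. A set $S\subseteq V(H)$ is
\emph{compact} if $|S|\le3w(v)$ for all $v\in S$. In that case
$|S|^2\le3w(S)$.

\begin{definition}\label{def:regions}
Let $H'$ be a spanning subgraph of $H$, and let $\mathcal R$ be a list of
subsets of $V(H)$, called \emph{regions}. A \emph{piece} is a subset of a region
$R$ with at least $|R|/L$ vertices. We call $(H',\mathcal R)$ a
\emph{$(\xi,L)$-region system} if:
\begin{enumerate}[label=(R\arabic*)]
\item Each vertex lies in at most $L$ regions, and $|R|/L\le w(v)\le L|R|$
whenever $v\in R$.
\item Any family of disjoint compact sets has at most $\xi W$ edges of
$E(H)\setminus E(H')$ inside its members.
\item Every compact set $S$ has a partition into singletons and pieces that cuts
at most $\xi w(S)$ edges of $H'$.
\end{enumerate}
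\end{definition}
By (R1), $\sum_R|R|^2\le L^2W$. Weights always refer to $H$, not to $H'$.

\paragraph{Fractional clusterings and budgets.}
A \emph{fractional clustering} of a graph, that is, a feasible solution of the
cluster LP, assigns $z_S\ge0$ to the nonempty vertex sets so that
$\sum_{S\ni v}z_S=1$ for every $v$. Put $y_{uv}=\sum_{S\ni u,v}z_S$. Let
$\lp_{uv}$ be $1-y_{uv}$ for an edge and $y_{uv}$ for a non-edge, and let
$\cost(z)=\sum_{uv}\lp_{uv}$.

A \emph{budget} $b$ assigns to each pair a number $b_{uv}$ that depends only on
its label and on $y_{uv}$. Let $U$ be the set of unclustered vertices. The
\emph{surplus} $\Psi_U(C)$ of $C\subseteq U$ is the total budget of the pairs in
$U$ that meet $C$, minus $e(C,U\setminus C)$, minus the number of non-edges
inside $C$. Writing $A$ for the adjacency matrix,
\begin{equation}\label{eq:surplus}
\begin{gathered}
\Psi_U(C)=\sum_{v\in C}f_U(v)+\sum_{\{u,v\}\subseteq C}g_{uv},\\
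f_U(v)=\sum_{u\in U-v}(b_{uv}-A_{uv}),\qquad g_{uv}=3A_{uv}-1-b_{uv}.
\end{gathered}
\end{equation}

The algorithm uses the two budgets $b^1,b^2$ of Lemma~\ref{lem:GS}. Every
approximate maximization in it is done by Lemma~\ref{lem:oracle}.

\begin{framed}
\noindent\textbf{Algorithm 1:} \RP$(H,p)$.\quad
\textbf{Parameter:} $\xi>0$ with $1/\xi$ an integer.
\begin{enumerate}[nosep]
\item Compute a $(\xi,L)$-region system $(H',\mathcal R)$ by
Lemma~\ref{lem:regions}.
\item Working in $(H')^p$, compute $z=\Price()$, then $\Peel(z,b^1)$ and
$\Peel(z,b^2)$.
\item Return whichever of the two clusterings is cheaper in $H^p$.
\end{enumerate}

\medskip\noindent$\Price()$: Let $\Lambda=L^2+1$, $\sigma=\xi/\Lambda^2$,
$T=2/(\sigma\xi)$ and $T'=(1+\xi)T$. Start with $\pi(v)=0$ for all $v\in V(H)$.
In each round $t=1,\dots,T$:
\begin{enumerate}[nosep]
\item For each region $R$, maximize $\gain(S)-\pi(S)$ over
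$S\subseteq\{v\in R:\pi(v)\le w(v)\}$ with additive error $\xi|R|^2/L^3$.
Choose $L$ copies of the result, unless it is empty.
\item For each $v$ with $p(v)>\pi(v)$, choose one copy of $Q_v+v$.
\item Let $a_t(v)$ be the number of copies chosen in this round that contain
$v$. Set $\pi(v)\gets\max\{0,\ \pi(v)+\sigma w(v)(a_t(v)-1)\}$.
\end{enumerate}
Add copies of the sets $\{v\}$ and $Q_v$ until every vertex is covered $T'$
times. Give each copy weight $1/T'$ and return the result.

\medskip\noindent$\Peel(z,b)$: Let $\tau=\xi/(2L^2)$ and
$\Phi_U(C)=\Psi_U(C)+4\xi w(C)$. Initially $U$ holds all vertices and all regions
are \emph{awake}. While $U\neq\emptyset$, apply the first rule that applies:
\begin{enumerate}[nosep]
\item If a set $C\subseteq U$ of the form $\{v\}$, $Q_v$ or $Q_v+v$, with
$v\in V(H)$, has $\Phi_U(C)\ge0$, output $C$ and remove it from $U$.
\item \emph{Examine} an awake region $R$: maximize $\Phi_U$ over the subsets of
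$R\cap U$ with additive error $\tau|R|^2$. If the result $C$ has
$\Phi_U(C)\ge\tau|R|^2$, output $C$ and remove it from $U$. Otherwise put $R$ to
sleep.
\end{enumerate}
A region $R$ wakes when the absolute changes of $f_U(v)$, $v\in R\cap U$, since
it fell asleep add up to more than $\tau|R|^2$.
\end{framed}

\begin{observation}\label{obs:feasible}
\Price{} returns a fractional clustering supported on normal sets.
\end{observation}
\begin{proof}
By (R1), $a_t(v)\le\Lambda$. A vertex with $\pi(v)>w(v)$ is in no chosen set, so
always $\pi(v)\le(1+\sigma\Lambda)w(v)\le2w(v)$. The final price is at least
$\sigma w(v)\sum_t(a_t(v)-1)$. Hence $\sum_ta_t(v)\le T+2/\sigma=T'$. The
vertices of $Q_v$ are covered at most $T$ times. So the last step is possible.
\end{proof}

\section{Analysis of \RP}\label{sec:analysis}

This section proves the following guarantee.

\begin{theorem}\label{thm:approx}
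For every fixed $\eps>0$ and a sufficiently small constant $\xi$, \RP{} runs in
$O(W)$ time and returns a normal clustering of cost at most
$\rho\cdot\opt(H,p)+\eps W$.
\end{theorem}

\begin{remark}
The hidden constant grows very quickly with $1/\eps$. The algorithm is not meant
to be practical.
\end{remark}

\subsection{Background on Budgets, Regularity and Expanders}

We import three results. Call a budget \emph{valid} if for every graph, every
fractional clustering of it, and every nonempty vertex set $U$, some nonempty
$C\subseteq U$ has $\Psi_U(C)\ge0$.

\begin{lemma}[Garc\'ia-Soriano and Schohn~\cite{GS}]\label{lem:GS}
There are valid budgets $b^1,b^2$ and a constant $\alpha\in(0,1)$ such that
$\alpha b^1_{uv}+(1-\alpha)b^2_{uv}\le\rho\cdot\lp_{uv}$ for every pair.
\end{lemma}

These are the budgets $\kappa_e$ and $B_e$ of their rounding analysis; see
Section~3.2 of~\cite{GS}, in particular the remark on rounding by dual
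separation. Their proof for $B_e$ verifies polynomial inequalities in exact
arithmetic.

Two-vertex graphs show that a valid budget is nonnegative. Therefore
\begin{equation}\label{eq:bounded}
0\le b^i_{uv}\le O(1)\cdot\lp_{uv}\qquad(i=1,2).
\end{equation}

\begin{remark}\label{rem:two}
The first budget comes from the cluster-based rounding of~\cite{Cao24}. It is
$2(1-y)/(2-y)$ on edges and $y/(2-y)$ on non-edges. The sets that meet, separate
and contain a pair have total $z$-weight $2-y$, $2(1-y)$ and $y$, respectively.
So $\sum_Sz_S\Psi_U(S\cap U)=0$, which proves validity. This budget is at most
$2\lp_{uv}$. Using it as both $b^1$ and $b^2$ gives all our results with $2$ in
place of $\rho$.
\end{remark}

\begin{lemma}[Gabber and Galil~\cite{GG}, by taking powers]\label{lem:expander}
For each $\lambda>0$ there is an $r$ with the following property. For every
perfect square $P$, one can build in $O(P)$ time an $r$-regular multigraph on
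$[P]$ whose adjacency matrix $M$ satisfies
$\bigl|\frac Pr\one_S^\top M\one_S-|S|^2\bigr|\le\lambda P|S|$ for all
$S\subseteq[P]$.
\end{lemma}

\begin{lemma}[Fox, Lov\'asz and Zhao {\cite[Theorem 2.1]{FLZ}}]\label{lem:FLZ}
Fix $\eta>0$. Given $M\in[-1,1]^{s\times s}$, a deterministic $O(s^2)$-time
algorithm finds $O(1)$ sets $S_i,T_i\subseteq[s]$ and numbers $c_i\in[-1,1]$ such
that $M-\sum_ic_i\one_{S_i}\one_{T_i}^\top$ has spectral norm at most $\eta s$.
\end{lemma}

We need a standard consequence of the last lemma (compare~\cite{FK,GS}).

\begin{lemma}\label{lem:oracle}
Fix $\Gamma,\tau>0$. Given a set of $s$ vertices with arbitrary weights $f(v)$
and pair weights $|g_{uv}|\le\Gamma$, the function
$\sum_{v\in S}f(v)+\sum_{\{u,v\}\subseteq S}g_{uv}$ can be maximized
deterministically with additive error $\tau s^2$ in $O(s^2)$ time.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:FLZ} to $g/\Gamma$ with zero diagonal and
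$\eta=\tau/(2\Gamma)$. For every $S$, the quadratic term is within $\tau s^2/4$
of $q(S)=\frac\Gamma2\sum_ic_i|S\cap S_i||S\cap T_i|$. The sets $S_i,T_i$ divide
the vertices into $O(1)$ atoms. The function $q$ depends only on how many
vertices $S$ takes from each atom, and one vertex changes it by $O(s)$. So we can
split the range of each count into $O(1)$ intervals such that $q$ varies by at
most $\tau s^2/2$ on each product of intervals. On each product, maximize the
linear term exactly by taking a prefix of each atom in decreasing order of $f$.
Evaluate these $O(1)$ candidates and return the best.
\end{proof}

\subsection{Dense Boxes Can Be Covered in Linear Time}

In this subsection $F$ is a bipartite graph with $|F|\le n^{O(1)}$ edges and no
isolated vertices. Its left degrees are at most $k$ and its right degrees at most
$d$. A \emph{box} is a pair $(X,Y)$ consisting of at most $d$ left vertices and
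at most $k$ right vertices. It contains the edges between $X$ and $Y$.

\begin{definition}
An \emph{$(\eta,L)$-cover} of $F$ is a list of at most $L|F|/(kd)$ boxes, with no
vertex in more than $L$ of them, for which we can declare at most $\eta|F|$ edges
\emph{exceptional} so that the following holds. Every box, listed or not,
contains at most $\eta kd$ \emph{missed} edges. Here an edge is missed if it is
neither exceptional nor in a listed box.
\end{definition}

If $|F|\le\eta kd$, the empty list is a cover. So we always assume
$kd<|F|/\eta$. We also take $1/\eta$ and $L$ to be integers. Let
$\ell=\lceil\log_2n\rceil$.

\begin{claim}\label{clm:color}
Let $P$ be a power of four with $k/\eta\le P<4k/\eta$. In $O(|F|\log2k)$ time we
can color the right vertices from $[P]$ and delete at most $\eta|F|$ edges so
that the neighbors of each left vertex have distinct colors. If $k\le\ell$, then
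$O(|F|)$ time suffices.
\end{claim}
\begin{proof}
A \emph{conflict} is a left vertex together with two of its neighbors of equal
color. With a single color there are at most $k|F|$ conflicts. In one pass we
split every color class in two. Go through the class, and put each vertex in the
half where it has fewer conflicts with the vertices already placed. With two
counters per left vertex, a pass takes $O(|F|)$ time, and at most half of the
conflicts survive it. After $\log_2P$ passes at most $\eta|F|$ conflicts remain.
Keeping one edge of each color at each left vertex deletes at most that many
edges.

If $k\le\ell$, we color the right vertices one at a time instead. Each left
vertex stores the colors of its already colored neighbors as a $P$-bit mask,
which takes $O(1)$ words. Give $x$ a color that occurs in the fewest masks of its
neighbors, and delete the edges from $x$ to the neighbors where it occurs. Each
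mask has at most $k$ ones, so we delete at most
$(k/P)\deg(x)\le\eta\deg(x)$ edges.

It remains to find that color in $O(\deg(x))$ time. Store $P$ counters of $i$
bits as $i$ masks, one per binary digit. Two such vectors can be added with
$O(i)$ bitwise operations. Summing the masks of the neighbors along a balanced
tree thus costs $\sum_iO(i\lceil\deg(x)/2^i\rceil)=O(\deg(x))$, where $i$ ranges
over the levels of the tree. To find a smallest counter, scan the digits from the
most significant one. At each digit, keep only the candidates that have a zero
there, if there are any.
\end{proof}

\begin{claim}\label{clm:base}
For each fixed $\eta$, an $(\eta,O(1))$-cover can be computed in $O(|F|\log2k)$
time, and in $O(|F|)$ time if $k\le\ell$.
\end{claim}
\begin{proof}
We construct a $(3\eta,O(1))$-cover, which suffices. Apply
Claim~\ref{clm:color} and declare the deleted edges exceptional. The remaining
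steps take $O(|F|)$ time. They delete further edges, and all quantities refer to
the current graph.

For left vertices $u,u'$, possibly equal, let $c(u,u')=|N(u)\cap N(u')|$. Put
$\varphi(u)=\sum_{u'}c(u,u')^2$, and note that $\sum_{u'}c(u,u')\le kd$. Let
$\theta=\eta^4/4$. Place the expander of Lemma~\ref{lem:expander}, with
$\lambda=\eta\theta/4$, on the colors.

\emph{Estimating $\varphi$.}
A \emph{key} of $u$ is a triple $(x,i,x')$ such that $x,x'\in N(u)$ and the color
of $x'$ is the $i$th expander neighbor of the color of $x$. The colors in $N(u)$
are distinct, so each edge at $u$ is used by at most $2r$ keys of $u$. We list the
keys of all left vertices, group equal keys by radix sort, and store the size of
each group. This takes $O(|F|)$ time, and deleting an edge changes $O(1)$ counts.

Let $\widehat\varphi(u)$ be $P/r$ times the sum of the counts of the keys of $u$.
It can be evaluated in time linear in the initial degree of $u$. The number of
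keys shared by $u$ and $u'$ is $\one_S^\top M\one_S$, where $S$ is the set of the
$c(u,u')$ colors on $N(u)\cap N(u')$. Summing Lemma~\ref{lem:expander} over $u'$
gives
\[
|\widehat\varphi(u)-\varphi(u)|\le\lambda P\cdot kd\le\theta k^2d.
\]

\emph{Extracting boxes.}
Visit each left vertex $u$ once. If $\widehat\varphi(u)<3\theta k^2d$, do
nothing. Otherwise compute, in $O(kd)$ time,
\[
Y=N(u),\qquad X=\{u':c(u,u')\ge\theta k\}.
\]
Then $|X|\le d/\theta$. List $(X,Y)$, split into at most $1/\theta$ boxes, and
delete the edges between $X$ and $Y$.

In this case $\varphi(u)\ge2\theta k^2d$ before the deletion, and the vertices
outside $X$ contribute at most $\theta k\cdot kd$ to it. Since $c(u,u')\le k$, the
number of deleted edges is $\sum_{u'\in X}c(u,u')\ge\theta kd$. So there are at
most $|F|/(\theta kd)$ extractions. They take $O(|F|)$ time and list at most
$|F|/(\theta^2kd)$ boxes. Moreover $X\ne\emptyset$ and $c(u,u)\ge c(u,u')$, so
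$u\in X$, and $u$ loses all its edges.

\emph{The remaining edges.}
Deletions never increase $\varphi$, so at the end $\varphi(u)\le4\theta k^2d$ for
all $u$. Suppose a box $(A,B)$ contains $e$ remaining edges. By Cauchy--Schwarz,
$\sum_{u,u'\in A}c(u,u')\ge\sum_{x\in B}|N(x)\cap A|^2\ge e^2/k$. A second
application gives
\[
\frac{e^4}{k^2d^2}\le\sum_{u,u'\in A}c(u,u')^2\le4\theta k^2d^2,
\]
and so $e\le\eta kd$.

\emph{Overlap.}
At most $\eta|F|/k$ left vertices and $\eta|F|/d$ right vertices lie in more than
$1/(\eta\theta^2)$ listed boxes. Remove them from all boxes and declare their at
most $2\eta|F|$ edges exceptional.
\end{proof}

\begin{lemma}\label{lem:cover}
For each fixed $\eta$, an $(\eta,O(1))$-cover can be computed in $O(|F|)$ time.
\end{lemma}
\begin{proof}
By Claim~\ref{clm:base} we may assume $k>\ell$. Let $q=\lceil k/\ell\rceil$, so
that $k\le q\ell\le2k$.

\emph{First level.}
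Sort all adjacency lists by one common order of the right vertices, using bucket
sort. Cut the list of each left vertex into at most $q$ \emph{chunks} of at most
$\ell$ consecutive entries. Making each chunk a left vertex gives a graph $F_1$
with the same edges and degree bounds $(\ell,d)$. With $\eta_1=\eta/18$, compute
an $(\eta_1,L_1)$-cover $(X_j,Y_j)_{j\in J}$ of $F_1$. By Claim~\ref{clm:base}
this takes $O(|F|)$ time.

\emph{Second level.}
Let $F_2$ join a left vertex $u$ of $F$ to $j\in J$ if some chunk of $u$ is in
$X_j$. Its left degrees are at most $L_1q$, its right degrees are at most $d$,
and $|F_2|\le d|J|\le L_1|F|/\ell$. Put
\[
\zeta=\frac{\eta}{6L_1},\qquad k_2=\frac{L_1q}{\zeta},\qquad
\eta_2=\frac{\eta\zeta}{6L_1}.
\]
Compute an $(\eta_2,L_2)$-cover of $F_2$ for the degree bounds $(k_2,d)$. This
takes time $O(|F_2|\log2k_2)=O(|F|)$.

\emph{Output.}
For each box $(X,J')$ of the second cover, list $(X,\bigcup_{j\in J'}Y_j)$. Its
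right side has at most $k_2\ell\le2L_1k/\zeta$ vertices, so we split it into
$O(1)$ boxes of $F$. There are $O(|F_2|/(k_2d))=O(|F|/(kd))$ boxes in all, and each
vertex lies in $O(1)$ of them. Declare an edge $ux$ exceptional if it is
exceptional in $F_1$, or if $x\in Y_j$ for an exceptional edge $uj$ of $F_2$.
There are at most $\eta_1|F|+\ell\eta_2|F_2|\le\eta|F|$ such edges.

\emph{Missed edges.}
Fix a box $(A,B)$ of $F$. Each missed edge $ux$ in it is of one of three kinds.
\begin{enumerate}
\item \emph{It is missed in $F_1$.} Cut $B$, in the common order, into at most $q$
blocks $B_i$ of at most $\ell$ vertices. Let $A_i$ be the set of chunks of
vertices of $A$ that meet $B_i$. The chunks of one vertex and the blocks are both
ordered, so they form at most $2q$ intersecting pairs. Hence
$\sum_i|A_i|\le2qd$, and the pairs $(A_i,B_i)$ split into at most $3q$ boxes of
$F_1$. These contain at most $3q\cdot\eta_1\ell d\le\eta kd/3$ missed edges.
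\item \emph{It lies in some $(X_j,Y_j)$ with $|Y_j\cap B|<\zeta\ell$.} Choosing
$u$, then $j$, then $x$ shows that there are at most
$d\cdot L_1q\cdot\zeta\ell\le\eta kd/3$ such edges.
\item \emph{It lies in some $(X_j,Y_j)$ with $|Y_j\cap B|\ge\zeta\ell$.} At most
$L_1k/(\zeta\ell)\le k_2$ indices $j$ have this property, so together with $A$
they form a box of $F_2$. The edge $uj$ must be missed in $F_2$. Thus there are at
most $\eta_2k_2d\cdot\ell\le\eta kd/3$ such edges $ux$.
\end{enumerate}
The total is at most $\eta kd$.
\end{proof}

\subsection{Covers Yield a Region System}

\begin{lemma}\label{lem:regions}
For each $\xi>0$ there is an integer $L$ such that a $(\xi,L)$-region system can
be computed in $O(W)$ time.
\end{lemma}
\begin{proof}
Let $\gamma\le\xi/10$ be a constant power of two. Call an edge $uv$ of $H$ with
$w(u)\le w(v)$ \emph{balanced} if $w(u)\ge\gamma w(v)$, and call $w(v)$ its
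\emph{scale}. The balanced edges of scale $d$ have both ends in
$V_d=\{v:\gamma d\le w(v)\le d\}$. Orient them arbitrarily to get a bipartite
graph $F_d$ between two copies of $V_d$. Apply Lemma~\ref{lem:cover} to each
nonempty $F_d$, with $k=d$ and $\eta=\gamma^4$. Let $H'$ consist of the edges that
lie in a listed box.

For a listed box $(X,Y)$ of $F_d$, call the vertex set $B=X\cup Y$ a \emph{patch}
of scale $d_B=d$. Then $|B|\le2d_B$, and $\gamma d_B\le w(v)\le d_B$ for $v\in B$.
Each vertex is in $O(1)$ sets $V_d$, and hence in at most $L_0=O(1)$ patches.
Every edge of $H'$ lies inside a patch.

\emph{Property (R2).}
Consider a family of disjoint compact sets. If a member $S$ contains an
unbalanced edge with heavier end $v$, then $|S|<3\gamma w(v)$. Charging such edges
to their heavier ends bounds their number by $3\gamma W$. There are at most
$\gamma W$ exceptional edges. Since $|S\cap V_d|\le3d$, the edges of $F_d$ inside
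$S$ lie in at most nine boxes. So the number of missed ones is at most
\[
\min\{|S\cap V_d|^2,\ 9\gamma^4d^2\}\le3\gamma^2d\,|S\cap V_d|.
\]
As $\sum_dd|V_d|\le2W/\gamma$, these numbers sum to at most $6\gamma W$. The total
is at most $10\gamma W\le\xi W$.

\emph{The regions and property (R1).}
Put
\[
\beta=\frac{\xi\gamma}{3L_0},\qquad h=\Bigl\lceil\frac{3L_0}{\beta}\Bigr\rceil,
\qquad\nu=\frac{\beta\xi}{9h^2}.
\]
\emph{Link} two patches if $|B\cap B'|\ge\nu\max\{d_B,d_{B'}\}$. A patch has at
most $2L_0/\nu$ links, and the scales of linked patches differ by a factor of at
most $1/\gamma$. For each patch $B$ with $|B|\ge\beta d_B$, let the region $R_B$
be the union of the patches within $h$ links of $B$. It is a union of $O(1)$
patches of scale $\Theta(d_B)$. So $|R_B|=\Theta(d_B)$, all its vertices have
weight $\Theta(d_B)$, and each vertex lies in $O(1)$ regions. This gives (R1) for
large $L$. The links and regions are found in linear time from the list of patches
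at each vertex.

\emph{Property (R3).}
Let $S$ be compact. Call a patch $B$ \emph{major} if $|B\cap S|\ge\beta d_B$. A
major patch satisfies $|S|/3\le d_B\le|S|/\beta$. It therefore contains at least
$\beta|S|/3$ vertices of $S$, and there are at most $h$ major patches.

Make a singleton of each vertex of $S$ that lies in no major patch, or in two
unlinked major patches. For any other vertex, its major patches belong to one
component of the link graph on the major patches. Group these vertices by that
component. A component has at most $h$ patches, so each group lies in a region.
Finally, break a group into singletons if its size is at most $\xi/3$ times its
least weight. By (R1), each surviving group is a piece once $L$ is large enough.

A cut edge of $H'$ inside $S$ is of one of three kinds.
\begin{enumerate}
\item It lies in a patch that is not major. Such a patch $B$ contains at most
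$|B\cap S|\beta d_B\le\beta w(B\cap S)/\gamma$ edges inside $S$. The total is at
most $\beta L_0w(S)/\gamma=\xi w(S)/3$.
\item One of its ends lies in two unlinked major patches. There are at most
$h^2\nu|S|/\beta$ such vertices, and hence at most
$h^2\nu|S|^2/\beta\le\xi w(S)/3$ such edges.
\item It lies inside a broken group. There are at most $\xi w(S)/3$ such
edges.\qedhere
\end{enumerate}
\end{proof}

\subsection{\Price{} Finds a Cheap Fractional Clustering}

\Price{} is a subgradient method for the Lagrangian dual; a multiplicative-weights
method was used for the cluster LP in~\cite{Cao25}. Let
$m_0=|E(H)\setminus E(H')|$.

\begin{lemma}\label{lem:price}
\Price{} runs in $O(W)$ time. In $(H')^p$, its output satisfies
$\cost(z)\le\opt(H,p)-m_0+6\xi W$.
\end{lemma}
\begin{proof}
There are $O(1)$ rounds. By (R1) and Lemma~\ref{lem:oracle}, each takes
$O(W+\sum_R|R|^2)=O(W)$ time.

Take an optimal normal clustering of $H^p$. Its clusters $S\subseteq V(H)$ are
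compact: isolating a vertex $v$ does not help, so $|S|\le2\deg_H(v)+1$. By (R2), its
cost in $(H')^p$ is at most $\opt(H,p)-m_0+2\xi W$. Split these clusters by (R3).
The resulting normal clustering $\mathcal P^*$ of $(H')^p$ costs at most
$\opt(H,p)-m_0+3\xi W$. Identity~\eqref{eq:val}, applied to $H'$, also holds for
$z$ by linearity. So it suffices to show that
$\val(z)\ge\val(\mathcal P^*)-3\xi W$.

Let $\pi_t$ be the prices at the start of round $t$, and let $\val_t$ be the total
value chosen in that round. Dropping a vertex with $\pi_t(v)>w(v)$ from $S$
increases $\gain(S)-\pi_t(S)$. So excluding these vertices does not change the
maximum over a region, and this maximum is nonnegative. Each region has at most
$L$ disjoint pieces. Comparing the chosen sets with the clusters of
$\mathcal P^*$ gives
\[
\val_t-\sum_v\pi_t(v)a_t(v)\ \ge\ \val(\mathcal P^*)-\sum_v\pi_t(v)
-L\sum_R\frac{\xi|R|^2}{L^3},
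\]
and the last term is at most $\xi W$. The price update satisfies
\[
\pi_{t+1}(v)^2\le\pi_t(v)^2+2\sigma w(v)\,\pi_t(v)(a_t(v)-1)
+\sigma^2w(v)^2\Lambda^2.
\]
Summing over $t$ yields $\sum_t\pi_t(v)(a_t(v)-1)\ge-T\xi w(v)/2$. Therefore
\[
\val(z)=\frac1{T'}\sum_t\val_t\ge\frac{\val(\mathcal P^*)-2\xi W}{1+\xi}
\ge\val(\mathcal P^*)-3\xi W,
\]
where the last step uses $\val(\mathcal P^*)\le W$.
\end{proof}

\subsection{\Peel{} Stays Within Its Budget}

Every $y_{uv}$ is a multiple of $1/T'$, so a budget is used at only $O(1)$
arguments. We raise these values by a factor of at most $1+\xi$, if necessary, to
make them rational. This preserves validity and~\eqref{eq:bounded}, and it makes
all arithmetic exact.

\begin{lemma}\label{lem:peel}
For $b\in\{b^1,b^2\}$, $\Peel(z,b)$ runs in $O(W)$ time and returns a normal
clustering of $(H')^p$ of cost at most $\sum_{uv}b_{uv}+4\xi W$.
\end{lemma}

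We first show that the procedure cannot get stuck.

\begin{claim}\label{clm:progress}
If $U\ne\emptyset$ and Rule~1 does not apply, then some region is awake.
\end{claim}
\begin{proof}
Call the sets $\{v\}$ and $Q_v$, for $v\in V(H)$, \emph{units}. The set $U$ is
always a union of units. By validity, some nonempty $C\subseteq U$ has
$\Psi_U(C)\ge0$.

\emph{We may take $C$ to be a union of units.}
Suppose $C$ splits $Q_v$. The vertices of $Q_v$ are interchangeable both in the
graph and in $z$. Pairs inside $Q_v$ have $\lp=0$, so they have $g=2$
by~\eqref{eq:bounded}. Hence the surplus of $C\setminus Q_v$ together with $t$
vertices of $Q_v$ is a convex function of $t$. It is therefore nonnegative at $t=0$
or at $t=p(v)$. If $C\subseteq Q_v$, it vanishes at $t=0$, and so it is nonnegative
at $t=p(v)$. In all cases we can undo the split and keep $C$ nonempty.

Now let $C$ be a minimal nonempty union of units with $\Psi_U(C)\ge0$. Since Rule~1
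does not apply, $C$ has at least two units. For each unit $I\subset C$, both $I$
and $C\setminus I$ have negative surplus. By~\eqref{eq:surplus}, the sum of $g$ over
the pairs between them is positive. As $g_{uv}\le3A_{uv}-1$,
\begin{equation}\label{eq:third}
\text{more than a third of the pairs between $I$ and $C\setminus I$ are edges.}
\end{equation}

\emph{The set $C$ is compact.}
Suppose $Q_v\subseteq C$. Then~\eqref{eq:third} forces $v\in C$ and
$|C\setminus Q_v|\le2$. If $C\setminus Q_v=\{v,u\}$, then $u\in V(H)$, because
every added clique has at least two vertices. But $u$ is adjacent to at most one of
the $p(v)+1\ge3$ other vertices of $C$, contradicting~\eqref{eq:third}. So
$C=Q_v+v$, and Rule~1 applies, which is again a contradiction. Thus
$C\subseteq V(H)$, and~\eqref{eq:third} gives $|C|\le3\deg_H(v)\le3w(v)$ for every
$v\in C$.

\emph{Some piece has a large margin.}
Partition $C$ by (R3). We have $g\le2$ on edges and $g<0$ on non-edges, so the
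surpluses of the parts sum to at least $-2\xi w(C)$. Some part $C'$ thus has
$\Psi_U(C')\ge-2\xi w(C')$, that is, $\Phi_U(C')\ge2\xi w(C')$. It is not a
singleton, since Rule~1 does not apply. So it is a piece of a region $R$, and (R1)
gives
\[
\Phi_U(C')\ge2\xi|R|^2/L^2=4\tau|R|^2.
\]
When a region $R$ falls asleep, all subsets of $R\cap U$ have $\Phi_U<2\tau|R|^2$.
Afterwards $U$ only shrinks and $g$ does not change. So they all have
$\Phi_U<3\tau|R|^2$ for as long as $R$ sleeps. Hence our region is awake.
\end{proof}

\begin{claim}\label{clm:time}
\Peel{} examines each region $O(1)$ times and runs in $O(W)$ time.
\end{claim}
\begin{proof}
By~\eqref{eq:bounded}, $b_{uv}-A_{uv}$ is bounded, and it vanishes unless $uv$ is an
edge or $y_{uv}>0$. A vertex $v\in V(H)$ lies in at most $T'$ sets of the support
of $z$, each of size $O(w(v))$. So only $O(w(v))$ pairs at $v$ contribute to
$f_U(v)$. We list them, with their values, in $O(w(v))$ time.

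With these lists we maintain $f_U(v)$ for all $v\in V(H)\cap U$ in $O(W)$ total
time. Each change of $f_U(v)$ updates the counters of at most $L$ regions. The three
tests of Rule~1 for $v$ take $O(1)$ time. We repeat them, through a work list, only
when $f_U(v)$ changes or when $v$ or $Q_v$ is removed.

An examination of $R$ takes $O(w(R)+|R|^2)=O(|R|^2)$ time. For $C\subseteq R\cap U$
we have $\Phi_U(C)\le O(|C||R|)$. So a successful examination removes $\Omega(|R|)$
vertices of $R$, and there are $O(1)$ of these. Over the whole run, the absolute
changes of $f_U$ on $R$ add up to $O(w(R))=O(|R|^2)$. So $R$ wakes $O(1)$ times,
which bounds the unsuccessful examinations. Finally, $\sum_R|R|^2=O(W)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:peel}]
By the two claims, \Peel{} empties $U$ in $O(W)$ time. It outputs only normal sets.
The budget of a pair, and its mistake if there is one, are counted in exactly one
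surplus: that of the first output set meeting the pair. Hence the cost is
$\sum_{uv}b_{uv}$ minus the sum of the surpluses of the output sets. Each output
set $C$ has surplus at least $-4\xi w(C)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Lemmas~\ref{lem:regions}, \ref{lem:price} and~\ref{lem:peel} give the running time.
By Lemmas~\ref{lem:GS} and~\ref{lem:peel}, one of the two clusterings costs at most
$(1+\xi)\rho\cost(z)+4\xi W$ in $(H')^p$. Restoring the dropped edges adds at most
$m_0$. By Lemma~\ref{lem:price} and $\opt(H,p)\le W$, its cost in $H^p$ is at most
\[
m_0+(1+\xi)\rho\,\bigl(\opt(H,p)-m_0+6\xi W\bigr)+4\xi W
\le\rho\cdot\opt(H,p)+30\xi W.
\]
Take $\xi\le\eps/30$.
\end{proof}

\section{Implementation in the Fully Dynamic Model}

We now make the running time proportional to the number of mistakes, and then
deduce Theorems~\ref{thm:dynamic} and~\ref{thm:static}.

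\begin{lemma}\label{lem:improve}
Fix $\eps\in(0,1)$. Given a stored clustering of $G$ and its list of mistakes
$D\ne\emptyset$, we can change it deterministically in $O(|D|)$ time into a
clustering with a list of mistakes $D'$, where $|D'|\le\rho\cdot\opt(G)+\eps|D|$.
\end{lemma}

Let $\delta=\eps/25000$, and let $\deg_D(v)$ be the number of mistakes at $v$. For a
cluster $C$ of size $s$, put $D(C)=\sum_{v\in C}\deg_D(v)$. Call $C$ \emph{tight} if
$D(C)<\delta s^2$. The \emph{core} of a tight cluster is
$K=\{v\in C:\deg_D(v)\le s/20\}$. Vertices in no core are \emph{free}. Cores play the
role of the atoms in preclustering~\cite{CLLN,Cao26}. For a tight cluster, put
$t_C=45D(C)/s$. Then
\begin{equation}\label{eq:core}
|C\setminus K|\le\frac{20D(C)}s\le\frac s{20},\qquad
e(K,V\setminus K)\le21D(C),\qquad
\frac{2e(K,V\setminus K)}{|K|}\le t_C.
\end{equation}

\begin{claim}\label{clm:core}
In an optimal clustering of $G$, each core $K\subseteq C$ lies in a single cluster
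$S$, and $|S\setminus K|\le t_C$. No cluster contains two cores.
\end{claim}
\begin{proof}
Suppose the optimal clustering separates $a$ pairs inside $K$. Making $K$ a cluster
of its own changes the cost by at most $-a+D(C)+e(K,V\setminus K)$. So
$a\le22\delta s^2$. Some vertex of $K$ is therefore separated from at most $s/8$
others in $K$, and its cluster $S$ has $|S\cap K|\ge4s/5$.

Splitting $S$ into $S\cap K$ and $S\setminus K$ does not help, so at least half of
the pairs between these sets are edges. Hence
\[
|S\setminus K|\le\frac{2e(K,V\setminus K)}{|S\cap K|}\le\frac s5.
\]
A vertex $u\in K\setminus S$ would have at least $4s/5-s/20$ mistakes. After moving
to $S$ it would have at most
$\deg_D(u)+|C\setminus S|+|S\setminus C|\le s/20+2s/5$, which is fewer. So
$K\subseteq S$, and the display gives $|S\setminus K|\le t_C<|K|$. If $S$ contained
two cores, this would fail for the smaller one.
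\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:improve}]
Let $H$ be the subgraph of $G$ induced by the free vertices. For a free vertex $v$,
let $p(v)$ be the maximum of $2e(v,K)-|K|$ over all cores $K$ if this maximum is at
least $2$. Otherwise let $p(v)=0$. Run \RP{} on $(H,p)$ with accuracy
$\eps'=\eps\delta/16$, and let $\mathcal P$ be its output. The new clustering of $G$
consists of the cores and the clusters of $\mathcal P$ inside $V(H)$. In addition,
each vertex $v$ that $\mathcal P$ places with $Q_v$ joins a core attaining $p(v)$.

\emph{Size of the instance.}
A vertex $v\in C$ has $\deg_G(v)+1\le|C|+\deg_D(v)$, and its neighbors can be listed
in that much time. Summed over the free vertices of $C$, the terms $|C|$ give at most
$D(C)/\delta$, whether or not $C$ is tight. Clusters with $D(C)=0$ have no free
vertices, and we never visit them. In the other tight clusters, the free vertices are
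found from $D$. So $(H,p)$ is built in $O(|D|)$ time. Since
$\deg_H(v)+p(v)\le\deg_G(v)$, we also get $W\le8|D|/\delta$.

\emph{Cost.}
Put
\[
Z=|E|-\sum_K\gain(K)-|E(H)|-p(V(H)),\qquad
\Delta=\sum_{C\text{ tight}}t_C^2\le4050\,\delta|D|.
\]
We have $Z\ge0$. Indeed, $\gain(K)$ is at most the number of edges inside $K$, and
$p(v)$ is at most the number of edges from $v$ to cores.

By~\eqref{eq:core}, at most $t_C$ vertices are adjacent to more than half of $K$
from outside. So at most $t_C$ vertices join $K$, and the pairs among them lower the
gain by at most $t_C^2$. With~\eqref{eq:val}, this gives
\[
|D'|\le Z+\cost(\mathcal P)+\Delta.
\]
Conversely, take an optimal clustering of $G$. By Claim~\ref{clm:core}, a cluster
$S$ that meets a core $K$ consists of $K$ and $t\le t_C$ free vertices. Thus
\[
\gain(S)\le\gain(K)+\sum_{v\in S\setminus K}(p(v)+1)+\binom t2
\le\gain(K)+p(S\setminus K)+t_C^2.
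\]
Place each of these free vertices $v$ in the cluster $Q_v+v$, keep the clusters that
meet no core, and leave the other sets $Q_v$ alone. This normal clustering shows that
$Z+\opt(H,p)\le\opt(G)+\Delta$. By Theorem~\ref{thm:approx} and $Z\ge0$,
\[
|D'|\le\rho\,(Z+\opt(H,p))+\eps'W+\Delta
\le\rho\cdot\opt(G)+3\Delta+\eps'W\le\rho\cdot\opt(G)+\eps|D|.
\]

\emph{Listing $D'$.}
Only free vertices move, so the mistakes with no free endpoint are copied from $D$.
For a free vertex $v$, we compare its neighbors with its new cluster. This takes
$O(1+\deg_G(v)+\deg_{D'}(v))$ time. Since $\opt(G)\le|D|$, we have $|D'|=O(|D|)$, and
the total is $O(|D|)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:static}]
Apply Lemma~\ref{lem:improve} repeatedly with a small accuracy $\eps_0$. Stop when no
mistakes remain, or when an application gives $|D'|>|D|/2$. The running times decrease
geometrically. In the second case $|D'|\le\rho\cdot\opt(G)+2\eps_0|D'|$, so the ratio
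is at most $\rho/(1-2\eps_0)\le\rho+\eps$. Starting from singleton clusters, where
$D=E$, gives the $O(n+m)$ bound.
\end{proof}

What remains is the reduction of Cao et al.~\cite{Cao26}, which we prove for
completeness.

\begin{proof}[Proof of Theorem~\ref{thm:dynamic}]
Use Theorem~\ref{thm:static} with ratio $c=\rho+\eps/2$, where $\eps\le1$. Choose a
constant $\sigma>0$ so small that
\[
c_1=\frac{c+3\sigma}{1-3\sigma}\le3\qquad\text{and}\qquad
\frac{c_1+3\sigma}{1-3\sigma}\le\rho+\eps.
\]
We store two copies of the clustering. The \emph{public} copy answers queries, and we
rebuild on the \emph{private} one.

The updates are divided into phases. At the start of a phase, let $\opt_0$ be the
optimum. We hold a list of $M\le c_1\opt_0$ pairs, in which the pairs of odd
multiplicity are exactly the mistakes of the public clustering. In particular,
$\opt_0\le M\le3\opt_0$. Preprocessing establishes this invariant.

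A \emph{rebuild} cancels repeated pairs in the list, by bucketing on endpoints. It
then runs Theorem~\ref{thm:static} on the private copy and logs its writes to that
copy. This takes $O(M+1)$ time. At the end of the phase the two copies exchange roles
in $O(1)$ time. The next rebuild begins by replaying the log on the copy that has
become private.

\emph{If $\sigma M<1$,} the phase has one update. We append the flipped pair to the
list and rebuild at once, in $O(1)$ time. The result is $c$-approximate, and its list
of mistakes satisfies the invariant.

\emph{Otherwise} the phase has $t=\lfloor\sigma M\rfloor\le3\sigma\opt_0$ updates. We
rebuild for the graph as it was at the start of the phase, and we spread the work
evenly over these $t=\Omega(M)$ updates. The flipped pairs go to a buffer. A flip
changes the cost of every clustering by one. So throughout the phase the public
clustering has ratio at most
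\[
\frac{M+t}{\opt_0-t}\le\frac{c_1+3\sigma}{1-3\sigma}\le\rho+\eps.
\]
At the end we concatenate the buffer with the new list of mistakes. The result has
length at most $c\opt_0+t\le c_1(\opt_0-t)$, which restores the invariant.

Finally, a phase lowers the optimum by at most $\max\{1,3\sigma\opt_0\}$. So the list
length $M'$ of the next phase satisfies $M=O(M'+1)$, and replaying the log fits within
the time of the next rebuild. Every update therefore takes $O(1)$ time.
\end{proof}

\end{document}
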